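\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\Null}{\operatorname{Null}}
\newcommand{\FSym}{\operatorname{FSym}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Hou}{\mathrm{Hou}}

\begin{document}

\title{Amenable Higman Embeddings and the Dehn Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
\begin{quote}
We prove that a finitely generated amenable group has Word Problem in NP if and only if it embeds in a finitely presented \emph{amenable} group with polynomial Dehn function. The embedding is quasi-isometric. The same holds for elementary amenable groups and for groups without non-abelian free subgroups, and for an arbitrary non-deterministic time bound the loss is polynomial. Thus the theorem of Birget, Ol'shanskii, Rips, and Sapir holds within each of these classes.
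\end{quote}

\section{Introduction}

The known Higman embeddings that control the Dehn function for an arbitrary group come from $S$-machines. The ambient groups they produce contain non-abelian free subgroups, however small the embedded group is. We show that the control of the Dehn function does not require this.

For a group $G$, let $\E(G)$ be the smallest class that contains $G$ and all elementary amenable groups and is closed under subgroups, extensions and directed unions.

\begin{theorem}\label{main}
Let $G$ be a finitely generated group. Suppose that the words representing the identity in $G$ form the language of a non-deterministic Turing machine whose time function is bounded by a non-decreasing function $f(n)\ge n$. Then $G$ embeds quasi-isometrically in a finitely presented group $H\in\E(G)$ such that $\delta_H(n)\preceq f(n^d)^d$ for some $d$.
\end{theorem}

Each property in the next statement passes from $G$ to every group in $\E(G)$. Moreover, a finitely generated subgroup of a group with polynomial Dehn function has Word Problem in NP \cite{BORS}. Hence:

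\begin{corollary}\label{cor}
Let $\mathcal C$ be the class of amenable groups, of elementary amenable groups, or of groups without non-abelian free subgroups. A finitely generated group in $\mathcal C$ has Word Problem in NP if and only if it embeds in a finitely presented group in $\mathcal C$ with polynomial Dehn function.
\end{corollary}

For example, Grigorchuk's group \cite{Gr} has Word Problem in P. So there is a finitely presented amenable group with polynomial Dehn function that contains an infinite finitely generated torsion group, and hence is not elementary amenable. Similarly, by \cite{MRUV} every finitely generated free solvable group embeds in a finitely presented elementary amenable group with polynomial Dehn function.

We do not optimize the exponent $d$, and our bound is far from the near-quadratic bounds sought when $H$ is unrestricted.

\subsection{Background}

Higman \cite{Hi} proved that every finitely generated recursively presented group embeds in a finitely presented group. Birget, Ol'shanskii, Rips, and Sapir \cite{BORS} bounded the Dehn function of the ambient group by $n^2f(n^2)^4$, and so characterized the groups with Word Problem in NP. Using the emulation in \cite{CW}, Wagner \cite{W} lowered this to $n^4+f(n)^{2+\varepsilon}$ for superadditive $f$. He also proposed his construction as a source of Higman embeddings with further prescribed properties. Amenability is out of its reach.

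Ol'shanskii and Osin \cite[Problem 1.7]{OO} asked whether Higman's theorem holds for amenable groups; see also \cite{BGH}. Every finitely generated recursively presented group satisfies the hypothesis of Theorem \ref{main} for some $f$, so the theorem covers that question. Our subject, however, is the isoperimetric bound. Amenable embeddings with such a bound were known for special metabelian groups, such as the lamplighter groups \cite{CT,KR}.

\subsection{The method}

A group may need exponentially many relators of length $n$, and each of them must get polynomial area. In a wreath product it is easy to impose them all at once, by one relation between functions on the set of possible computations. But then the Word Problem can express that a Boolean formula holds at every point of that set. This is coNP-hard, so a polynomial Dehn function is not to be expected.

We avoid this by placing the steps of a computation on the rows and columns of a grid. A row meets a column in one point, so a short word inspects only polynomially many computations. The rows and columns generate an explicit finite group, whose relations fall into polynomially many orbits of a group of automorphisms. This reduces the problem to polynomially many relators of each length. A counter machine then converts these into the relations of one lamplighter subgroup, which follow from finitely many relations.

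Several ingredients are borrowed. We use Barrington's branching programs \cite{Ba}, the reversible tree traversal of \cite{LMT}, and a variant of the embedding of Neumann and Neumann \cite{NN}. Central relators are killed by a form of mitosis \cite{BDH}, which was recently applied to finiteness properties in \cite{BM}. The groups of Section \ref{sec-orthant} are labelled versions of those of Houghton \cite{Ho} and Bieri and Sach \cite{BS}, and we study them by Brown's method \cite{Br}. Piecewise translation groups also underlie the finitely presented simple amenable group of \cite{OAI}. The last step uses Baumslag's endomorphism \cite{Bau}, accelerated in characteristic two as in \cite{KR}.

\subsection{Outline of contents}

Section \ref{sec-pres} fixes the language for area estimates, and Section \ref{sec-wreath} treats four wreath-like constructions. Section \ref{sec-list} makes the reduction to polynomially many relators. Sections \ref{sec-orthant} and \ref{sec-finite} pass to a finite presentation. Theorem \ref{main} is proved in Section \ref{sec-proof}.

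\section{Polynomial presentations}\label{sec-pres}

Every group comes with a generating alphabet, possibly infinite. Its letters are indexed by tuples of natural numbers of bounded length. The \emph{weight} of a tuple, or of its letter, is one more than the sum of its entries. The \emph{size} $|w|$ of a word is the sum of the weights of its letters. We write $\poly(m)$ for a polynomial bound that does not depend on any index. A word is \emph{null} if it represents $1$, and $\Null(\Gamma)$ is the set of null words of $\Gamma$.

A \emph{list} is a family of words $r_\iota$, indexed by such tuples, which a logarithmic-space transducer prints when given $\iota$ in unary. Apart from the programs in Section \ref{sec-programs}, our lists are given by explicit formulas in boundedly many integer parameters. Finite unions of lists are lists, and so is the result of substituting a list for the letters in a list.

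As a relator, $r_\iota$ has the weight of $\iota$, and a member of $\Null(\Gamma)$ has weight equal to its size. The \emph{area} of $w$ over a set $\mathcal R$ of relators is the least total weight in an expression of $w$ as a product of conjugates of elements of $\mathcal R^{\pm1}$. A family of words or equations is \emph{cheap} over $\mathcal R$ if their areas are polynomial in their sizes, or in their weights if they form a list. Cheapness is transitive. A group $\Gamma$ is \emph{polynomially presented} by a set $\mathcal R$ of null words if $\Null(\Gamma)$ is cheap over $\mathcal R$.

\begin{definition}
An embedding $\Gamma\le\Gamma'$, given on letters by a list, is \emph{tame} if $\Gamma'\in\E(\Gamma)$ and $\Gamma'$ is polynomially presented by a list together with $\Null(\Gamma)$.
\end{definition}

A composite of tame embeddings is tame. We always take the union of the lists as its list.

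A \emph{permutation of $X$ with labels in $B$} is a bijection $(x,b)\mapsto(gx,\lambda(x)b)$ of $X\times B$. The finitely supported ones form the group $B\wr\FSym(X)$. Given a further point $*$, identify $B$ with the labels at $*$, and let $\tau_x$ be the transposition of $*$ and $x$.

\begin{lemma}\label{star}
A null word with $m$ letters in $B\wr\FSym(X\cup\{*\})$ can be reduced to null words of $B$, of no greater total size, by $\poly(m)$ applications of the relators
\[
\tau_x^2,\quad(\tau_x\tau_y)^3,\quad(\tau_x\tau_y\tau_x\tau_z)^2,\quad[b,\tau_x\tau_y\tau_x],\quad[b,\tau_xb'\tau_x].
\]
Here $x,y,z$ are distinct points, $b,b'$ are letters of $B$, and all of them occur in the word.
\end{lemma}

\begin{proof}
The first three families define the symmetric group on any finite set containing $*$ \cite[Section 6.2]{CM}. Applied to at most five points, they give the rule for conjugating one transposition by another at bounded cost. Sorting then handles words in the $\tau_x$. By the fourth family, each letter $b$ can be moved to the left in the form $b$ or $\tau_xb\tau_x$. By the fifth family and its conjugates, labels at different points commute.
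\end{proof}

\section{Wreath-like constructions}\label{sec-wreath}

\subsection{Towers}

Let $F$ be $C_2$ or $A_5$ with its natural action. A \emph{tower} of height $N$ consists of groups $P_0,\dots,P_N$ with alphabets $Y_\ell$ and embeddings $\psi_\ell\colon P_\ell\to P_{\ell-1}\wr F$. Put $R_0=P_0$ and $R_\ell=R_{\ell-1}\wr F$, and identify $R_{\ell-1}$ with the first coordinate of $R_\ell$. The maps $\psi_\ell$ embed $P_\ell$ in $R_\ell$.

The group $R=R_N$ acts on a rooted tree with labels in $P_0$ at the leaves. Each element has a \emph{section} in $R_\ell$ at every vertex of height $\ell$. The letters of $R$ are those of the $Y_\ell$ and the elements of the top copies $F_\ell\le R_\ell$ of $F$. We require that all sections of a letter $y\in Y_\ell$ be represented by words of size $\poly(|y|+N)$ over the relevant $Y_j$. The \emph{tower relators} are:
\begin{enumerate}[label=(T\arabic*)]
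\item the multiplication table of $F_\ell$;
\item $[y,\pi y'\pi^{-1}]$ if $\pi(1)\ne1$ and $[y,\pi]$ if $\pi(1)=1$, for $\pi\in F_\ell$ and letters $y,y'$ of $R_{\ell-1}$;
\item the equations $y=\psi_\ell(y)$ for $y\in Y_\ell$.
\end{enumerate}

\begin{lemma}\label{tower}
Every section of a word of size $m$ is represented by a word of size $\poly(m+N)$. A null word of size $m$ has area $\poly(m+N)$ over the tower relators and the sets $\Null(P_\ell)$.
\end{lemma}

\begin{proof}
Given $w$, we construct words $w_\nu$ representing its sections, starting at the root. Each $w_\nu$ has one block for each letter of $w$. If $\nu$ has height $\ell$, the block is either that letter itself or a word over $Y_\ell$ of polynomial size representing one of its sections.

To pass to the children of $\nu$, expand the letters of $Y_\ell$ by (T3) and separate the coordinates by (T1) and (T2). Then shorten each expanded block using one null word of $P_{\ell-1}$. This has polynomial cost, and proves the first claim.

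Call $\nu$ active if $w_\nu$ has a letter outside $Y_\ell$. Such a letter of $w$ passes to at most one child, so there are at most $m$ active vertices at each height. If $w$ is null, expand only at active vertices. Wherever we stop, $w_\nu$ is a null word of $P_\ell$.
\end{proof}

\subsection{Mitosis}

Let $\Gamma$ have alphabet $Y$. Take $F=A_5$, $P_\ell=\Gamma$ for all $\ell\in\Z$, and $\psi_\ell(g)=(g,g,1,1,1)$. Let $U(\Gamma)$ be the direct limit of the towers between heights $-N$ and $N$. Shifting heights is an automorphism of it. Put
\[
J=\Big\{k\in\Z^5:\sum k_i=0\Big\}\rtimes A_5,\qquad\Pi(\Gamma)=U(\Gamma)^5\rtimes J,
\]
where $J$ shifts and permutes the five factors. The letters of $\Pi(\Gamma)$ are $Y$ and $F_0$, both at height $0$ in the first factor, and a finite generating set of $J$ containing $A_5$. Those outside $Y$ are called \emph{new}. The construction $\Pi$ is a functor.

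\begin{lemma}\label{mitosis}
The embedding $\Gamma\le\Pi(\Gamma)$ is tame, with a list $\mathcal M$ depending only on $Y$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item There are fixed words $a,b$ in the new letters, centralizing the second factor, such that $w=awa^{-1}\cdot bwb^{-1}$ is cheap over $\mathcal M$ for words $w$ over $Y$. So $w$ is cheap over $\mathcal M$, $[w,a]$ and $[w,b]$.
\item Every letter of $\Pi(\Gamma)$ is a product of boundedly many commutators of words with boundedly many letters.
\item Suppose that $\Gamma$ is perfect, $Y$ is finite, and $\mathcal S\subset\Null(\Gamma)$ is a list. Then $\mathcal M\cup\mathcal S$ is cheap over a finite set of null words and the commutators $[r,y]$, where $r\in\mathcal M\cup\mathcal S$ and $y$ is a letter of $\Pi(\Gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the letters of $U(\Gamma)^5$ as conjugates of $Y\cup F_0$ by shortest words in $J$. Let $\mathcal M$ consist of a finite presentation of $J$, relators saying that $Y\cup F_0$ commutes with generators of its stabilizer in $J$, the tower relators, and the commutators of letters from different factors.

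The group $J$ is virtually abelian, so the action of $J$ on the letters of $U(\Gamma)^5$ is cheap. A null word of size $m$ therefore reduces to null words in towers of height $O(m)$, and Lemma \ref{tower} applies. Clearly $\Pi(\Gamma)\in\E(\Gamma)$.

For (a), let $a$ lower the heights in the first factor and raise them in the third. Let $b=\pi a$, where $\pi\in F_0$ and $\pi(1)=2$. For a letter the equation is (T3), and for a word it follows by (T2). If $w$ commutes with $a$ and $b$, it reads $w=w^2$.

Part (b) follows from (a), since $J$ and $A_5$ are perfect.

For (c), the words of $\mathcal S$ are handled by (a). Up to conjugation, all but finitely many relators of $\mathcal M$ have the form $[y,u]$, where for fixed $u$ the letter $y$ ranges over all of $Y$ or all of $F_0$. When these commutators are central, $w\mapsto[w,u]$ is a homomorphism to an abelian group. Each $y$ equals a fixed product of commutators of words in the same letters. So $[y,u]=1$ follows from boundedly many relators.
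\end{proof}

\subsection{Attaching towers}

Let $R_n$ be a family of elementary amenable tower groups with $F=C_2$ and finite alphabets, polynomially presented by a common list. Here $n$ is an index tuple, it is part of the index of each letter of $R_n$, and the height of $R_n$ is polynomial in its weight. Let $\varphi_n\colon P_{n,0}\to B$ be homomorphisms, given on letters by a list. Then $\bigoplus R_n$ acts on the disjoint union $X$ of the sets of leaves, with labels in $B$. Put
\[
B^\sharp=\big(B\wr\FSym(X\cup\{*\})\big)\rtimes\bigoplus_nR_n.
\]
Leaves are vectors over $\mathbb F_2$. The letters of $B^\sharp$ are those of $B$, those of the $R_n$, and the transpositions $\tau_n$ of $*$ with the leaf $0$ of $R_n$.

\begin{lemma}\label{attach}
The embedding $B\le B^\sharp$ is tame, with a list that depends only on the alphabet of $B$, the towers, and the words $\varphi_n(y)$. For $\rho\in\Null(P_{n,0})$ and a letter $b$ of $B$, the commutator $[\varphi_n(\rho),b]$ is cheap over this list alone.
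\end{lemma}

\begin{proof}
Let $s_\ell$ generate $F_\ell$. For a leaf $x$ of $R_n$ put $g_x=s_N^{x_N}\cdots s_1^{x_1}$ and $\tau_x=g_x\tau_ng_x^{-1}$. The list consists of:
\begin{enumerate}[label=(\roman*)]
\item the list for the $R_n$, and the commutators of the letters of $R_n$ with the letters of $B$, the letters of $R_{n'}$, and $\tau_{n'}$, for $n'\ne n$;
\item $[\tau_n,s_\ell ys_\ell]$ for letters $y$ of $R_{n,\ell-1}$, and $p\tau_np^{-1}=\varphi_n(p)^{-1}\tau_n\varphi_n(p)$ for letters $p$ of $P_{n,0}$;
\item the relators of Lemma \ref{star} for leaves with at most two non-zero coordinates.
\end{enumerate}
For a letter $r$ of $R_n$, the element $g_{rx}^{-1}rg_x$ fixes the leaf $0$. By Lemma \ref{tower} it is a word of polynomial size in the elements $s_\ell ys_\ell$ and $p$. So the rule $r\tau_xr^{-1}=\lambda^{-1}\tau_{rx}\lambda$ is cheap, where $\lambda\in B$ is the label of $r$ at $x$.

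Any three leaves are moved to leaves as in (iii) by a word of polynomial size in the $s_\ell$. Hence all relators of Lemma \ref{star} are cheap. Given a null word, move the letters of the $R_n$ to the right, cancel them by (i), and apply Lemma \ref{star}.

Finally, $\rho=1$ is cheap by (i), so $\varphi_n(\rho)$ commutes cheaply with $\tau_n$ by (ii). Thus it equals $\tau_n\varphi_n(\rho)\tau_n$, which commutes with $b$ by (iii).
\end{proof}

\subsection{Finite generation}

\begin{lemma}\label{fg}
Every group $\Gamma=\Pi(\Gamma_0)$ has a tame embedding in a group with a finite alphabet.
\end{lemma}

\begin{proof}
Enumerate the letters as $x_0,x_1,\dots$ by a polynomial pairing function, unused indices standing for $1$. In $B=\Gamma\wr\langle t\rangle$ the elements $u_i=t^ix_it^{-i}$ commute. Let $\Z\wr\Z=\langle\xi,s\rangle$ act on $\bigoplus_\Z B$ as follows: $s$ shifts, and $\xi$ conjugates the $i$-th summand by $u_i$ for $i\ge0$ and fixes the others. Let $\Gamma'$ be the semidirect product.

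Take the list of commutators saying that distinct conjugates of $\Gamma$ by powers of $t$, of $B$ by powers of $s$, and of $\xi$ by powers of $s$ commute. Add the relators describing the action of $s^{-i}\xi s^i$ on the letters of $B$. In a word of size $m$, moving the conjugates of $\xi$ to the right conjugates each letter by at most $m$ of the commuting elements $u_i$, with $i\le m$. The embedding is therefore tame.

The commutators $[u_i,t^{\pm1}]$ are words of length $O(i+1)$ in $\xi,s,t$. From their conjugates by $t^{-i}$, for words $w,w'$ over $\Gamma$, we get an element of $B$ supported on $\{0,1\}$ with value $w$ at $0$, and one supported on $\{-1,0\}$ with value $w'$ at $0$. Their commutator is $[w,w']$. By Lemma \ref{mitosis}(b), the $x_i$ are thus given by a list of words in $\xi,s,t$. Substituting these words in all relators and derivations leaves the alphabet $\{\xi,s,t\}$.
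\end{proof}

\section{From exponentially many relators to a list}\label{sec-list}

\begin{proposition}\label{list}
Let $G$ and $f$ be as in Theorem \ref{main}. There is a tame embedding $G\le B_3$ such that every $w\in\Null(G)$ has area at most $\poly(f(|w|))$ over its list.
\end{proposition}

\subsection{Programs}\label{sec-programs}

Put $B_0=\Pi(G)$. An \emph{instruction} is a triple $(i,\epsilon,g)$, where $g$ is $1$ or a letter of $B_0$ or its inverse. Its value at a vector $v$ over $\mathbb F_2$ is $g$ if $v_i=\epsilon$, and $1$ otherwise. A \emph{program} is a sequence of instructions, evaluated by multiplying their values.

The Cook--Levin construction gives a formula $\phi_n$ in conjunctive normal form on $V=\mathbb F_2^N$, with $N=\poly(n)$. Its satisfying vectors encode the words of length at most $n$ together with accepting computations of length at most $n$. Using one variable for each position and letter, the encoded word is the value $w_n(v)$ of a program.

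Fix a $5$-cycle $\gamma\in A_5\le J$ with $\gamma(1)=2$. By Barrington's theorem \cite{Ba}, there is a program of length $\poly(n)$ over $A_5$ whose value $\gamma_n(v)$ is $\gamma$ if $v$ satisfies $\phi_n$, and $1$ otherwise. Both constructions run in logarithmic space. Let $\beta_n$ be the program for $[w_n,\gamma_n]$, and let $k$ be its length. Then
\begin{equation}\label{true}
\beta_n(v)=1\ \text{ in } B_0\quad\text{for every }v\in V,
\end{equation}
because either $\gamma_n(v)=1$ or $w_n(v)$ is null. The objects $N$, $V$, $k$ and those below depend on $n$, which we often suppress.

\subsection{The grid group}

Let $L$ be generated by $z$, $z'$ and a basis $e_1,\dots,e_N$ of $V$. For $p,q\in V$ put $z_p=pzp^{-1}$, $z'_q=qz'q^{-1}$ and $c_{pq}=(z'_qz_p)^2$. The relators of $L$ are the usual ones of $V$ and
\begin{equation}\label{grid}
z_p^2,\quad z_q'^2,\quad[z_p,z_{p'}],\quad[z'_q,z'_{q'}],\quad c_{pq}^k,\quad[c_{pq},z_{p'}],\quad[c_{pq},z'_{q'}]\qquad(p'\ne p,\ q'\ne q).
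\end{equation}

\begin{lemma}\label{gridlemma}
The groups $L$ are finite and are polynomially presented by these relators, uniformly in $n$.
\end{lemma}

\begin{proof}
Each $z_{p'}$ and $z'_{q'}$ centralizes or inverts $c_{pq}$. If $(p',q')\ne(p,q)$, then $c_{pq}$ is inverted by at most one of the two, so it commutes with $c_{p'q'}$. A word can therefore be collected at polynomial cost into a product of distinct $z_p$, distinct $z'_q$, powers $c_{pq}^j$ with $0\le j<k$, and an element of $V$.

These normal forms are distinct. Indeed, let $\Delta$ be the dihedral group of order $4k$, generated by two involutions. In $\Delta^{V\times V}\rtimes V$, with $V$ translating diagonally, send $z_p$ to the first involution on row $p$ and $z'_q$ to the second on column $q$.
\end{proof}

Let $E$ be the group of affine maps $v\mapsto uv+t$ of $V$ with $u$ unitriangular. It acts on $L$ by
\[
z_p\mapsto z_{up},\qquad z'_q\mapsto z'_{uq+t},\qquad v\mapsto uv,
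\]
and hence on $\Pi(L)$. View $E$ as a unitriangular matrix group. Order its elementary matrices $\alpha_1,\dots,\alpha_M$ by decreasing distance from the diagonal. Then $E_\ell=\langle\alpha_1,\dots,\alpha_\ell\rangle$ equals $E_{\ell-1}\rtimes\langle\alpha_\ell\rangle$. It is polynomially presented by the squares and the commutation rules of its letters, as one sees by collecting one column at a time.

Define a tower by
\[
P_\ell=\Pi(L)\rtimes E_\ell,\qquad\psi_\ell(y)=(y,\alpha_\ell y\alpha_\ell)\ \text{ for }y\in P_{\ell-1},\qquad\psi_\ell(\alpha_\ell)=s_\ell.
\]
The sections of a letter are $1$ or conjugates of it by elements of $E$, so they have size $\poly(n)$. Call the tower group $R''_n$. It is elementary amenable and depends on $G$ only through $N$ and $k$.

\begin{lemma}\label{index}
The groups $R''_n$ are polynomially presented by a common list.
\end{lemma}

\begin{proof}
Take the tower relators. At each height add the list $\mathcal M$ for $\Pi(L)$, the relators of $E_\ell$, and those for its action on the letters of $\Pi(L)$. At the top height add the relators of $V$ and those relators \eqref{grid} in which $p=q=0$ and $p',q'$ are basis vectors.

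By Lemmas \ref{tower} and \ref{mitosis}, it suffices to show that $\Null(L)$ is cheap at every height. Here we also use that the images of a letter under $E$ have size $\poly(n)$, so that the letters of $E_\ell$ can be collected.

Every non-zero vector is mapped to a basis vector by a unitriangular matrix. So every relator \eqref{grid} is conjugate under $V$ and $E$ to one in our list. The conjugation is cheap, since only words in $V$ need to be shortened along the way. By Lemma \ref{gridlemma}, $\Null(L)$ is cheap at the top.

Now fix $\ell$. By (T3), a letter $y$ of $L$ at the top equals $y$ at height $\ell$ times a word of polynomial size supported off the first subtree of height $\ell$. By (T2), this second factor commutes cheaply with all letters of height $\ell$. Hence a word $\rho\in\Null(L)$ at height $\ell$ is cheaply equal to a word commuting with these letters. Lemma \ref{mitosis}(a) shows that it is cheap.
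\end{proof}

\subsection{Rows and columns}

We attach towers twice. All trees have leaf set $V$, and $V_\ell=\mathbb F_2^\ell$ acts by translations at height $\ell$.

First take a tower $R_{n,a}$ for each $a\in\{1,\dots,2k\}$. To $a=2j-1$ assign the $j$-th instruction of $\beta_n$ from the right, and to even $a$ an instruction with $g=1$. For the instruction $(i,\epsilon,g)$, let $P_0=\Z$, with $1\mapsto g\in B_0$. For $\ell<i$, let $P_\ell=\Z\times V_\ell$, where $\Z$ consists of the constant labels. For $\ell\ge i$, let $P_\ell=\Z^2\rtimes V_\ell$, where $\Z^2$ is generated by the indicator functions of $v_i=0$ and $v_i=1$. Lemma \ref{tower} gives a list for these towers. Let $B_1=B_0^\sharp$, with leaves written $(a,q)$. It contains:
\begin{itemize}
\item the element $h$ of $\bigoplus_aR_{n,a}$ whose label at $(a,q)$ is the value at $q$ of the instruction assigned to $a$;
\item the translation $\nu(v)$ by $v$ on all $2k$ trees;
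\item for $b\in\{0,1\}$, the product $y_b$ of the transpositions of $(a,0)$ and $(a+1,0)$ over all $a\equiv b\pmod2$, where $a+1$ is read modulo $2k$.
\end{itemize}

Let $C$ be the group of the tower with $P_0=C_2$ and $P_\ell=V_\ell$ for $\ell\ge1$. For each $b$ there is a homomorphism $C\to B_1$. It sends the label at the leaf $0$ to $y_b$, and lets tree automorphisms act on all $2k$ trees at once.

Next take towers $R'_{n,b}$ for $b\in\{0,1\}$, with $P_\ell=C\times V_\ell$, where $C$ consists of the constant labels. Attach them to $B_1$ by these two homomorphisms. Let $B_2=B_1^\sharp$, with leaves written $(b,p)$. Define in $B_2$:
\begin{itemize}
\item $z$, the transposition of $(0,0)$ and $(1,0)$, with label $h$ from the first to the second and $h^{-1}$ back;
\item $z'$, the element of $R'_{n,0}\times R'_{n,1}$ with constant label $y_b$ on the tree $b$;
\item for $v\in V$, the element that translates both trees by $v$ with constant label $\nu(v)$.
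\end{itemize}
All of these are words of size $\poly(n)$. The same construction, with $G$ replaced by the free group on its alphabet, gives a group $B_2^{\mathrm{fr}}$ with the same letters and the same list. That list polynomially presents $B_2^{\mathrm{fr}}$.

\begin{lemma}\label{rows}
In $B_2^{\mathrm{fr}}$ these elements satisfy all relators of $L$ except the $c_{pq}^k$. The element $c_{pq}^k$ is a finitely supported label function whose values are conjugates of $\beta_n(p+q)^{\pm1}$. Its value at the point $((0,p),(1,q))$ is $\beta_n(p+q)$. Consequently the elements define a homomorphism $L\to B_2$.
\end{lemma}

\begin{proof}
Consider the points $((b,p),(a,q))$, which carry labels in the free version of $B_0$. The element $z_p$ is supported on the row $p$. It changes $b$, with label the value of instruction $a$ at $p+q$ or its inverse. The element $z'_q$ is supported on the column $q$, and changes $a$.

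Distinct $z_p$ have disjoint supports in the second wreath product. Distinct $z'_q$ commute in $C\times C$. The commutator $c_{pq}$ lies in the finitely supported normal subgroups of both semidirect products. So it is determined by its action, which is supported on the $4k$ points in row $p$ and column $q$. This gives all relators except $c_{pq}^k$.

On these $4k$ points, $z_p$ and $z'_q$ alternate around one cycle:
\[
(b,a)=(0,1),\ (1,1),\ (1,2),\ (0,2),\ (0,3),\ \dots
\]
The element $c_{pq}^k=(z'_qz_p)^{2k}$ goes once around it. Starting at $(0,1)$, the labels multiply to $\beta_n(p+q)$. The last claim now follows from \eqref{true}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{list}]
Attach the towers $R''_n$ to $\Pi(B_2)$ by the induced homomorphisms $\Pi(L)\to\Pi(B_2)$, and call the result $B_3$. By Lemmas \ref{mitosis}, \ref{attach} and \ref{index}, the embedding $G\le B_3$ is tame. All costs below are over its list, and are $\poly(n)$.

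Let $w\in\Null(G)$ and $n=f(|w|)$. Choose $v$ satisfying $\phi_n$ with $w_n(v)=w$. By Lemma \ref{attach}, the image of $c_{0v}^k$ commutes cheaply with the letters of $B_2$. In particular it commutes cheaply with a letter $y$ of $B_0$ placed at the point $((0,0),(1,v))$. By Lemma \ref{rows}, in $B_2^{\mathrm{fr}}$ this commutator is conjugate to $[\beta_n(v),y]$ by a word of size $\poly(n)$. Hence $[\beta_n(v),y]$ is cheap.

Now $\beta_n(v)$ is cheaply equal to $w$ in the first factor of $U(G)^5$ times $w^{-1}$ in the second. So $w$ commutes cheaply with the words $a,b$ of Lemma \ref{mitosis}(a), and therefore $w$ is cheap.
\end{proof}

\section{Orthant groups}\label{sec-orthant}

\subsection{Houghton groups}

Let $\Lambda=\{*\}\cup(\Z\times\{1,2,3,4\})$. Let $\Hou$ be the group of permutations of $\Lambda$ that, outside a finite set, translate each of the eight half-lines to a half-line of the same sign. It is generated by the translations $t_i$ of the four lines, the group $S=\mathrm{Sym}(4)$ permuting the lines, its copy $S^+$ permuting the non-negative half-lines, and $\tau_{(0,1)}$. For another treatment of areas in Houghton's groups see \cite[Appendix A]{DM}.

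\begin{lemma}\label{houghton}
For a finitely generated group $A$, the group $A\wr_\Lambda\Hou$ is polynomially presented by a finite set and $\Null(A)$.
\end{lemma}

\begin{proof}
The finite set consists of the boundedly many relations used below. Put $t=t_1t_2t_3t_4$. For $g\in S$ let $g_{\ge a}=t^ag^+t^{-a}$ and $g_{<a}=gg_{\ge a}^{-1}$. In the first formula the $t_i$ with $g(i)=i$ can be cheaply omitted. So if $g,g'$ have disjoint supports, then $g_{<a}$ and $g'_{\ge c}$ commute cheaply for all $a,c$.

We claim that $S_{<a}$ and $S_{\ge c}$ commute cheaply whenever $a\le c$. For $c-a\le1$ this is a conjugate of a defining relation. Otherwise let $b$ be a midpoint, and let $g,g'$ be transpositions. Write $g'=vuv^{-1}$ with $u$ disjoint from $g$. The claim for $(b,c)$ gives $g'_{\ge c}=v_{\ge b}u_{\ge c}v_{\ge b}^{-1}$. This commutes with $g_{<a}$ by disjointness and the claim for $(a,b)$. Each halving multiplies the cost by a constant and adds a polynomial, which proves the claim.

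Put $\tau_{(c,i)}=t_i^c\tau_{(0,i)}t_i^{-c}$. Conjugation by $t_j$ and by $S$ permutes these words correctly and cheaply. Let $g$ be a transposition and $a\le c$. Choose $j$ fixed by $g$ and $v\in S$ with $v(j)=i$. Then $\tau_{(c,i)}=v_{\ge c}\tau_{(c,j)}v_{\ge c}^{-1}$ commutes cheaply with $g_{<a}$. Symmetrically, it commutes cheaply with $g_{\ge a}$ for $a>c$. So $S^+$ also permutes these words correctly and cheaply.

Any three points other than $*$ can be moved to different lines, and then to position $0$, by a word of linear length in the $t_i$, $S$ and $S^+$. These letters commute with $A$. Hence all relators of Lemma \ref{star} are cheap.

Finally, $\Hou/\FSym(\Lambda)$ is virtually abelian. A null word can be collected in this quotient in polynomially many steps, through words of polynomial length. Each step leaves a bounded word in the $\tau_x$, which we move to the left along with the letters of $A$. Lemma \ref{star} finishes the proof.
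\end{proof}

\subsection{Labelled piecewise translations}

Let $D$ be a finite set and $B$ a group. A \emph{label system} assigns to each $I\subset D$ a finitely generated group $A_I$ of functions $\N^I\to B$, with $A_\varnothing=B$, such that the following holds. For $\lambda\in A_I$, $w\in\N^I$ and $I'\subset I$, the function $v\mapsto\lambda(w+v)$ on $\N^{I'}$ lies in $A_{I'}$ and has length $\poly(|\lambda|+|w|)$. If $I'=I$, then conversely $|\lambda|$ is polynomial in this length and $|w|$.

Let $\Omega=\bigsqcup_{I\subset D}\N^I\times\Lambda$. Each copy of $\N^I$ is a \emph{slot} of type $I$. A \emph{cell} of type $I'$ is a subset $w+\N^{I'}$ of a slot. A \emph{grid} on $\N^I$ is a product of partitions of $\N$ into $\{0\},\dots,\{m-1\},[m,\infty)$, where $m$ may depend on the coordinate.

Let $H(A)$ be the group of permutations of $\Omega$ with labels in $B$ that satisfy two conditions. On finitely many slots there are grids, each cell of which is translated onto a cell of the same type $I'$ with label function in $A_{I'}$. The other slots are carried onto slots of the same type without labels, each half-line of $\Lambda$ being translated to one of the same sign. Passing to finer grids shows that this is a group. We identify $A_I$ with the labels on the slot $*$ of type $I$.

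\begin{lemma}\label{orthant}
The group $H=H(A)$ is finitely generated, and is polynomially presented by a finite set and the sets $\Null(A_I)$. If $A_I$ is elementary amenable for all $I\ne\varnothing$, then $H\in\E(B)$.
\end{lemma}

\begin{proof}
\textbf{1.} \emph{The complex.} A \emph{tile} is the restriction of an element of $H$ to a slot of type $I$, up to precomposition with $A_I$. Each $h\in H$ thus defines a \emph{tiling} $h\T_0$. The stabilizer of $\T_0$ is $K=\prod_I(A_I\wr_\Lambda\Hou)$.

To \emph{cut} a tile in the direction $i\in I$ is to replace it by its restrictions to $e_i+\N^I$ and $\N^{I\setminus i}$. The result is again a tiling, since shifting a half-line of slots makes room for the extra tile. Choose $\varepsilon_{I,i}\in H$ so that $\varepsilon_{I,i}\T_0$ is obtained by cutting the slot $*$ of type $I$.

Let $Z$ have the tilings as vertices and the cuts as edges. Attach a square for each pair of cuts of different tiles. For two directions $i,j$ in one tile, attach a hexagon comparing a cut in direction $i$, followed by cuts of both pieces in direction $j$, with the same path for $j,i$. Since $\Hou$ is $2$-transitive, there are finitely many orbits of cells. Up to conjugacy, the edge stabilizers are the stabilizers in $K$ of a slot $*$, and they are finitely generated.

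\textbf{2.} \emph{Connectivity and distortion.} Every tiling can be cut to one whose tiles are cells, and from there to any sufficiently fine grid refinement of $\T_0$. So $Z$ is connected, and $H$ is generated by $K$ and the $\varepsilon_{I,i}$.

A word of length $m$ is described by grids of depth $O(m)$ on $O(m)$ slots, with translations of size $O(m)$. Its label on a cell is a product of $m$ restricted labels of generators, so it has length $\poly(m)$. Therefore $K$ and the edge stabilizers are polynomially distorted in $H$. Also, the tilings on a loop of length $m$ have a common descendant $\mathcal D$ reached by $\poly(m)$ cuts.

\textbf{3.} \emph{Filling loops.} Let $\mathcal G$ be a grid refinement of $\T$, reached by $\ell$ cuts. Order $D$. Call a directed path from $\T$ to $\mathcal G$ \emph{sorted} if it never cuts a tile in direction $i$ while that tile still needs a cut in a direction $j<i$. Two sorted paths make the same cuts, so they differ by $O(\ell^2)$ squares.

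A cut in direction $i$, followed by a sorted path, can be sorted using $\poly(\ell)$ faces. Indeed, let $j<i$ be the least direction in which the tile needs cutting, if there is one. Use squares to bring the $j$-cuts of its two pieces forward in pairs, and use hexagons to move the $i$-cut past each pair. We then face the same problem on each resulting slab, with $j$ exhausted, and there are at most $|D|$ such rounds. By induction on length, any two directed paths from $\T$ to $\mathcal G$ differ by $\poly(\ell)$ faces.

Now join each vertex of a loop of length $m$ to $\mathcal D$. For an edge starting at $\T$, extend the two resulting paths from $\T$ to $\mathcal D$ to a grid refinement of $\T$ of polynomial size. This fills the loop by $\poly(m)$ faces. Each is the translate of one of finitely many standard faces by an element of length $\poly(m)$.

\textbf{4.} \emph{Areas.} As relators take those of Lemma \ref{houghton}, the commutators between the factors of $K$, the equations conjugating generators of the edge stabilizers through the $\varepsilon_{I,i}$, and one word for each standard face.

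A null word of length $m$ traces a loop in $Z$, which we fill as in Step 3. Choose representatives in $H$ of polynomial length for the vertices. Lift each edge to a word $\kappa\varepsilon^{\pm1}\kappa'$ joining them, with $\kappa,\kappa'\in K$ of polynomial length. Two such lifts of an edge with the same endpoints differ by moving an element of the edge stabilizer through $\varepsilon$. By Step 2 and Lemma \ref{houghton} this is cheap. So the word around each face is cheaply conjugate to a relator, and the word around the boundary is cheaply equal to the given one.

\textbf{5.} \emph{Structure.} Let $H_r$ be the normal subgroup of elements supported on finitely many cells of dimension at most $r$. Then $H/H_{|D|}$ is virtually abelian and $H_0=B\wr\FSym(\Omega)$.

For $r\ge1$, say that two $r$-cells have the same germ if they share an $r$-cell. The group $H_r$ acts on germs by finitely supported permutations. Translation vectors map the kernel of this action to an abelian group. Every finitely generated subgroup of the remaining kernel maps, by restriction to deep cells, to a finite product of groups $A_I$ with $|I|=r$, with kernel in $H_{r-1}$. So $H_r/H_{r-1}$ is elementary amenable, and $H\in\E(B)$.
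\end{proof}

\section{From a list to finitely many relators}\label{sec-finite}

\begin{proposition}\label{finite}
Let $\Gamma$ have a finite alphabet $X$, and let $\mathcal S\subset\Null(\Gamma)$ be a list. There are a finitely generated group $H\in\E(\Gamma)$ containing $\Gamma$ and a finite set $\mathcal R\subset\Null(H)$ such that:
\begin{enumerate}[label=(\alph*)]
\item $H$ is polynomially presented by $\mathcal R\cup\Null(\Gamma)$;
\item the commutators $[r,x]$ with $r\in\mathcal S$ and $x\in X$ are cheap over $\mathcal R$.
\end{enumerate}
\end{proposition}

\subsection{The machine}

Reindex $\mathcal S$ as $r_0,r_1,\dots$. Storing the work tape of the transducer in counters gives a deterministic counter machine that, on input $n$, prints $r_n$ from right to left in time $\poly(n)$. We arrange that it takes at least $n$ steps, halts with $n$ in its first counter, and has a clock counter that every instruction increases. Printing instructions are unconditional and change no other counter.

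The graph of all configurations is a forest. The component of the $n$-th start configuration contains one halting configuration and no other start configuration. By the clock, its directed paths have length $\poly(n)$. So its counters are bounded by $\poly(n)$, and it has $\poly(n)$ vertices.

Let $D_0$ be the set of counters. Take a copy $D_x$ of $D_0$ for each $x\in X$, and let $D$ be the disjoint union of all these sets. Replace each edge that prints $x^{\pm1}$ by a path which moves all counters, one unit at a time, from $D_0$ to $D_x$, crosses an edge labelled $x^{\pm1}$, moves them back, and advances the clock. Reversed edges get inverse labels. The components above are still trees of size $\poly(n)$. There are finitely many kinds of edges, each acting by a translation on a finite union of cells.

Let $A_\varnothing=\Gamma$. For $\varnothing\ne I\subset D_x$ let $A_I$ consist of the constant functions with values in $\langle x\rangle$, and let the other $A_I$ be trivial. This is a label system. Put $\Gamma^*=H(A)$, and let $\Gamma^{\mathrm{fr}}$ be the same group with $\Gamma$ replaced by the free group on $X$. By Lemma \ref{orthant}, $\Gamma^{\mathrm{fr}}$ has a finite presentation with polynomial Dehn function. Its generators map to generators of $\Gamma^*$.

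\begin{lemma}\label{machine}
There are $c,\theta\in\Gamma^*$ generating $C_2\wr\Z$, with lamp $c$ and shift $\theta$, with the following property. Put $\rho_j=[c,\theta^jc\theta^{-j}]$. Then the commutators $[r_n,x]$ are cheap over a finite set of null words and the commutators $[\rho_j,y]$, where $y$ is a letter of $\Gamma^*$ and $\rho_j$ has weight $j$.
\end{lemma}

\begin{proof}
Take a labelled and an unlabelled copy of the forest. Join the two copies of each start configuration by an edge, and do the same for each halting configuration. Order the edges at each vertex cyclically by their kinds. Let $\theta_0$ send a directed edge to the edge that follows its reverse in this order, multiplying by its label. This permutes the directed edges by translations on finitely many cells. The label $x^{\pm1}$ occurs only on cells of type $D_x$.

Let $d_n$ be the edge from the unlabelled to the labelled $n$-th start configuration. Its orbit walks around the labelled tree as far as the halting configuration, and returns through the unlabelled tree. The orbit has length $\ell_n$ with $n\le\ell_n\le\poly(n)$, and contains no other $d_{n'}$. Labels on side branches cancel, so the product of its labels is $r_n$.

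Place four copies of the set of directed edges, indexed by $\mathbb F_2^2$, in slots of type $D$. Keep the labels only on the copy $0$. Let $\theta\in\Gamma^{\mathrm{fr}}$ act as $\theta_0$ on the copies, except that it also interchanges the two coordinates of $\mathbb F_2^2$ on arriving at some $d_n$. Let $c$ add $(1,0)$ on the four copies of every $d_n$, and fix all other points.

The supports of $c$ and $\theta^jc\theta^{-j}$ meet only over those $d_n$ with $\ell_n\mid j$. There the two elements act as translations of $\mathbb F_2^2$ with labels in $\langle r_n\rangle$. So $\rho_j$ is a label function with such values, and it is trivial in $\Gamma^*$. The lengths $\ell_n$ are unbounded, so the conjugates of $c$ are independent, and $\langle c,\theta\rangle=C_2\wr\Z$ in $\Gamma^*$.

For $j=\ell_n$, the conjugate $\theta^jc\theta^{-j}$ adds $(0,1)$ over $d_n$, with label $r_n^{\pm1}$ between the copies $0$ and $(0,1)$. So $\rho_j$ has label $r_n^{\pm1}$ at a point $u$ over $d_n$. The label $x$ at $u$ is a word $x_u$ of length $\poly(n)$. In $\Gamma^{\mathrm{fr}}$, the commutator $[\rho_j,x_u]$ is conjugate to $[r_n^{\pm1},x]$ by a word of length $\poly(n)$. The finite presentation of $\Gamma^{\mathrm{fr}}$ proves this at polynomial cost.
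\end{proof}

\subsection{The lamplighter relations}

Let $W=\langle c,\theta\rangle$, and regard $c,\theta$ as letters of $\Gamma^*$. Let $\sigma$ be the endomorphism of $W$ given by $c\mapsto c\,\theta c\theta^{-1}$ and $\theta\mapsto\theta$. Writing lamp configurations as Laurent polynomials, it multiplies them by $1+\theta$. For $w\in W$ let $\hat w\colon\N\to\Gamma^*$ be the function $v\mapsto\sigma^v(w)$.

These functions form a group $A'_{\{1\}}\cong W$. With $A'_\varnothing=\Gamma^*$ they form a label system for $D=\{1\}$, because $\sigma^v$ changes the extreme degrees of a polynomial by at most $v$. Put $H=H(A')$. By Lemma \ref{orthant}, $H\in\E(\Gamma)$.

Let $u_i$ be the slot $(i,1)$ of type $\varnothing$. For a letter $y$ of $\Gamma^*$, let $y_0$ be the label $y$ at $u_0$, and put $y_i=t_1^iy_0t_1^{-i}$, where $t_1$ translates slots of type $\varnothing$. A \emph{point word} is a word in the $y_i$ with $i\ge0$.

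Let $s\in H$ act on the ray carrying the $\hat w$ by $v+1\mapsto v$ and $0\mapsto u_0$, send $u_i$ to $u_{i+1}$ for $i\ge0$, and fix everything else. Let $\mathcal R$ contain the finite sets of Lemmas \ref{orthant} and \ref{machine}, the relators of the cyclic groups $A_I$, and the following true relations:
\begin{enumerate}[label=(\roman*)]
\item a finite presentation, given by Lemma \ref{orthant}, of the analogous group with free labels at the points and no labels on the rays;
\item $\hat c$ and $\hat\theta$ commute with $t_1$ and all $y_0$;
\item $s\hat ws^{-1}=\widehat{\sigma(w)}\,w_0$ for $w\in\{c,\theta\}$;
\item $\hat c^2=1$ and $\hat\rho_1=1$.
\end{enumerate}
By (i), the equations $sy_is^{-1}=y_{i+1}$ and the commutation of labels at different points are cheap. By (ii), point words commute cheaply with words in $\hat c,\hat\theta$.

\begin{lemma}\label{lamp}
Each $\hat\rho_j$ is equal, at cost $\poly(j)$ over $\mathcal R$, to a point word of length $\poly(j)$.
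\end{lemma}

\begin{proof}
Write $c_i=\hat\theta^i\hat c\hat\theta^{-i}$, and write $\sim$ for equality up to a point word. By (iii), $s^n\hat\theta s^{-n}\sim\hat\theta$ at cost $\poly(n)$. We claim that $s^nc_0s^{-n}\sim c_0c_n$ when $n$ is a power of $2$. For $n=1$ this is (iii). Conjugating the claim for $n$ by $s^n$, and applying it twice more, gives
\[
s^{2n}c_0s^{-2n}\sim c_0c_n\cdot c_nc_{2n}=c_0c_{2n}.
\]
Doubling $n$ multiplies the cost and the length of the point word by a constant, up to polynomial terms. So both are $\poly(n)$.

The lemma holds for $j=1$. Otherwise write $j=n+i$, with $n$ a power of $2$ and $0<i\le n$. Conjugating $\hat\rho_i\sim1$ by $s^n$ gives $[c_0c_n,\,c_ic_j]\sim1$. This commutator is a product of conjugates of
\[
[c_0,c_i],\qquad[c_0,c_j],\qquad[c_n,c_i],\qquad[c_n,c_j].
\]
All but the second are conjugate to some $\hat\rho_{i'}^{\pm1}$ with $0\le i'\le n$. So $\hat\rho_j\sim1$ follows from four instances with index at most $n$. The recursion has logarithmic depth, so the cost and length are polynomial.
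\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
The element $y_{-1}'=s^{-1}y_0s$ is the label $y$ at the origin of the ray. It commutes cheaply with point words, and so with $\hat\rho_j$ by Lemma \ref{lamp}. By (ii) and (iii), conjugation by $s$ turns $[\hat\rho_j,y'_{-1}]$ cheaply into $[\rho_j,y]$ at $u_0$. Hence the commutators $[\rho_j,y]$ are cheap over $\mathcal R$, and Lemma \ref{machine} gives (b).

By Lemma \ref{orthant}, $\Null(\Gamma^*)$ is cheap over $\mathcal R\cup\Null(\Gamma)$. The point word in Lemma \ref{lamp} is null, so it is cheap over the same set, and hence so is $\hat\rho_j$. The group $W$ is polynomially presented by $c^2$ and the $\rho_j$. Lemma \ref{orthant}, applied to $H$, now gives (a).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

\subsection{Dehn function bound}

Let $B_3$ be given by Proposition \ref{list}. By Lemma \ref{fg}, embed $\Pi(B_3)$ tamely in a group $B_4$ with a finite alphabet. Put $\Gamma=\Pi(\Pi(B_4))$. The embedding $G\le\Gamma$ is tame; let $\mathcal S$ be its list.

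The group $\Pi(B_4)$ is finitely generated and perfect. By Lemma \ref{mitosis}(c), $\mathcal S$ is cheap over a finite set $\mathcal R_0$ of null words and the commutators of words of $\mathcal S$ with letters. Let $H$ and $\mathcal R$ be given by Proposition \ref{finite}, and add $\mathcal R_0$ to $\mathcal R$. Then $H\in\E(G)$, and $\mathcal S$ is cheap over $\mathcal R$.

Consider a null word of length $n$ in $H$. By Proposition \ref{finite}(a) and tameness, it has area $\poly(n)$ over $\mathcal R\cup\mathcal S\cup\Null(G)$. The null words of $G$ that occur have length at most $\poly(n)$. By Proposition \ref{list}, each has area at most $\poly(f(\poly(n)))$ over $\mathcal S$, and therefore over $\mathcal R$. Thus $\mathcal R$ is a finite presentation of $H$, and $\delta_H(n)\preceq f(n^d)^d$ for some $d$.

\subsection{Distortion}

Each construction applied to a group $B$ above acts on a set with labels in $B$. For $\Pi$ we use the labels at the leaves of any finite tower containing the element. Given a subadditive length function on $B$, let $\|g\|$ be the supremum of the lengths of the labels of $g$. This is again subadditive, and it extends the given function. Start with the word length on $G$ and iterate.

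Every letter of $B_3$ has norm at most $1$. Indeed, the labels of $R_{n,a}$ on letters are letters of $B_0$ or trivial, and the images of $C$ have norm $0$. The labels on letters of $R''_n$ are new letters of $\Pi$ or images of $1$, $z$, $z'_q$ or $v\in V$. Of these only $z$ has positive norm, and $\|z\|=\|h\|\le1$. The labels of $\xi$ in Lemma \ref{fg} are single letters, and each generator of $\Gamma^*$ has finitely many labels. So the generators of $\Gamma^*$ have finite norm, and $G$ is undistorted in $\Gamma^*$.

Finally, let $g\in\Gamma^*$ be represented by a word of length $m$ in the generators of $H$. Follow the slot $*$ of type $\varnothing$ along this word; the labels it collects multiply to $g$. While it lies in slots of type $\varnothing$, each step contributes a label of bounded length. During an excursion of $\ell$ steps in the rays it stays at depth $O(\ell)$, and collects labels $\theta^{\pm1}$ and $\sigma^v(c)$ with $v=O(\ell)$. Their product has shift $O(\ell)$ and lamps within distance $O(\ell)$ of the origin, so its length in $W$ is $O(\ell)$. Hence $g$ has length $O(m)$ in $\Gamma^*$. The embedding $G\le H$ is therefore quasi-isometric, which completes the proof. \qed

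\end{document}
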